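\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\loc}{{\rm loc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\medskip\noindent{\sc Step #1.}}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}

\title[Singular weak solutions of stationary Navier--Stokes]{Regular and singular weak solutions of the stationary Navier--Stokes equations in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the interior regularity problem for $W^{1,2}$-solutions of the stationary Navier--Stokes equations in dimension $d\geq5$, and answer it in the negative for every $d\geq8$. We show that weak solutions in $L^q_\loc$ are regular if $q\geq4$ and $q>\frac{d-1}2$. For $d\geq 8$ we give an unforced suitable weak solution which is singular on a line and lies in $L^q_\loc$ for all $q<\frac{d-1}2$. In all sufficiently high dimensions partial regularity fails as well: there are unforced weak solutions which satisfy the local energy equality and are unbounded on every open set.
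\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the interior regularity of weak solutions to
\begin{equation}\label{eq}
-\Delta u+(u\cdot\nabla)u+\nabla p=f,\qquad \nabla\cdot u=0\qquad\mbox{in $\Omega$},
\end{equation}
where $\Omega\subset\R^d$ is open and $d\geq5$. A \emph{weak solution} is a pair $(u,p)\in W^{1,2}_\loc(\Omega;\R^d)\times L^1_\loc(\Omega)$ which satisfies \eqref{eq} in the sense of distributions. We write
$$
\theta:=\tfrac12|u|^2+p
$$
for the head pressure. A weak solution is \emph{suitable} if $u\in L^3_\loc$, $p\in L^{3/2}_\loc$ and
\begin{equation}\label{lei}
\int|\nabla u|^2\varphi\leq\int\tfrac12|u|^2\Delta\varphi+\theta\, u\cdot\nabla\varphi+f\cdot u\,\varphi\qquad\mbox{for all $0\leq\varphi\in C_c^\infty(\Omega)$}.
\end{equation}
A point is \emph{singular} if $u$ is essentially unbounded in each of its neighborhoods.

For $d\leq4$ and smooth $f$, every weak solution is smooth, see \cite{Ger79,Galdi}. Whether this remains true for $d\geq5$, where the Dirichlet energy is supercritical, is a long-standing question. It has been studied as a model for the three-dimensional evolution problem, and three kinds of results are known.

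First, the singular set of a suitable weak solution is $\mathcal H^{d-4}$-negligible for $d=5$ by Struwe \cite{Str88} and for $d=6$ by Dong and Strain \cite{DS12}, in analogy with \cite{CKN}. The question of partial regularity above dimension five goes back to \cite{Str88}. Second, for bounded $f$ there exists at least one regular solution in several situations: in the interior of bounded domains for $d=5,6$ \cite{FR94b,FR96}, on the torus for $d\leq15$ \cite{FR95}, and on $\R^d$ for $d\leq 15$ and compactly supported $f$ \cite{Str95,LY22}. Third, there are conditional results. Scaling suggests the condition $u\in L^d_\loc$, which is indeed sufficient \cite{Galdi}. Frehse and R\r{u}\v{z}i\v{c}ka \cite{FR98} showed that in bounded domains $u\in L^q$ with $q\geq4$ and $q>\frac d2$ is already enough.

Our first result replaces $d$ by $d-1$ in the last condition.

\begin{theorem}\label{T:1}
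Let $d\geq5$, $f\in L^\infty_\loc(\Omega;\R^d)$, and let $(u,p)$ be a weak solution of \eqref{eq}. Suppose that $u\in L^q_\loc(\Omega;\R^d)$ with
\begin{equation}\label{qcond}
q\geq4\qquad\mbox{and}\qquad q>\frac{d-1}2.
\end{equation}
Then $u$ is locally bounded. Consequently, $u\in W^{2,s}_\loc$ for all $s<\infty$, and $u$ is smooth if $f$ is.
\end{theorem}

Our starting point is the work of Bella and Sch\"affner \cite{BS21,BS22} on nonuniformly elliptic equations. For quadratic growth and ellipticity bounds $\lambda\leq\mu$, they prove that subsolutions are locally bounded if $\mu\in L^s$, $\lambda^{-1}\in L^t$ and $\frac1s+\frac1t<\frac2{d-1}$. The dimension drops by one because the cut-off function in the Caccioppoli inequality is optimized, so that Sobolev's inequality is needed only on spheres. Building on \cite{FSS98}, they also show in \cite{BS22} what obstructs any further gain: thin tubes around a line, which cross every sphere and carry large values into the domain.

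Both parts of this picture apply to \eqref{eq}, because smooth solutions satisfy
\begin{equation}\label{head}
-\Delta\theta+u\cdot\nabla\theta\leq f\cdot u.
\end{equation}
If $u_i=\sum_j\partial_j\Psi_{ij}$ with $\Psi$ skew-symmetric, the left-hand side equals $-\nabla\cdot((I+\Psi)\nabla\theta)$. This is an operator of the type considered in \cite{BS22}, with $\lambda=1$ and $\mu\leq1+|\Psi|^2$. The optimized cut-off leads to Theorem~\ref{T:1}. The tubes indicate where to look for singularities. Heuristically, a stream of radius $\varrho$ needs speed $\varrho^{-2}$ to transport $\theta$ over a unit distance, and then its Dirichlet energy is of order $\varrho^{d-7}$. Unlike in the linear theory, the coefficient cannot be chosen freely, and the stream has to sustain itself. Our second result shows that it can.

\begin{theorem}\label{T:negative}
Let $d\geq8$, $h:=\frac{2(d-5)}{d-1}$, and write $x=(x_1,x')\in\R\times\R^{d-1}$. Then
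\begin{equation}\label{example}
u(x)=h\,\frac{(-(d-3)x_1,\;x')}{|x'|^2},\qquad p(x)=\frac{(d-3)h-\frac12h^2}{|x'|^2}
\end{equation}
is a suitable weak solution of \eqref{eq} in $\R^d$ with $f=0$, and \eqref{lei} holds with equality. Its singular set is the line $\{x'=0\}$, and $u\in L^q_\loc$ for every $q<\frac{d-1}2$.
\end{theorem}

Thus weak solutions need not be regular for $d\geq8$, and for $d\geq9$ the number $\frac{d-1}2$ is the exact threshold for interior regularity among Lebesgue exponents.

\begin{remark}
The field \eqref{example} is $(-1)$-homogeneous. For $d\geq4$ there are no nontrivial $(-1)$-homogeneous solutions which are smooth away from the origin, see \cite{Sve11} and the extension in \cite{BGLWX}. These results do not apply to \eqref{example}, which has two singular points on the unit sphere. Irregular stationary solutions in $L^2$ were constructed by convex integration for $d\geq4$ in \cite{Lu19}. We are not aware of an earlier singular solution in $W^{1,2}$ with smooth force.
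\end{remark}

One might still hope that the singular set is small, as it is for $d=5,6$. Our third result rules this out in high dimensions.

\begin{theorem}\label{T:everywhere}
There exists $d_0\geq8$ such that for every $d\geq d_0$ and every $\e>0$ there is a suitable weak solution $(u,p)$ of \eqref{eq} in $\R^d$ with $f=0$ and with equality in \eqref{lei}, such that every point of $\R^d$ is singular and
$$
\|u\|_{W^{1,2}(B_1)}+\|u\|_{L^3(B_1)}+\|p\|_{L^3(B_1)}\leq\e.
$$
\end{theorem}

\begin{remark}
We do not decide the regularity problem for $d=5,6,7$, nor the endpoint $q=\frac{d-1}2$, and we do not compute $d_0$. Theorems~\ref{T:negative} and~\ref{T:everywhere} concern interior regularity, and their singular sets reach the boundary of any ball they enter. They make no assertion about the Dirichlet problem with smooth force and zero boundary values.
\end{remark}

Let us comment on the origin of the methods. The use of \eqref{head} and the passage from bounds on $\theta_+$ to regularity are due to Frehse and R\r{u}\v{z}i\v{c}ka \cite{FR94a,FR94b} and Struwe \cite{Str95}. For equations with divergence-free drift, the selection of good spheres appears in \cite{FR96,Kon07,AD}, and \cite{AD} treats the threshold $\frac{d-1}2$ for the linear problem; see \cite{AAKT} for a recent development of the linear theory. Velocity fields that are linear in some of the variables are classical in the study of stagnation point flows \cite{DR06}. We use them to reduce \eqref{eq} to a scalar equation of fourth order, into whose solutions we insert point singularities one at a time. This follows the gluing strategy for semilinear equations of \cite{MP96}; for dense singular sets in other problems, see \cite{Pac93,Riv95}. Since there is no maximum principle for the linearized fourth-order operator, we invert it by means of a weighted coercivity estimate.

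\section{Regularity, proof of Theorem~\ref{T:1}}

We use the following variant of the optimization lemma \cite[Lemma~1]{BS22}, adapted to a drift term. It is proved in the appendix.

\begin{lemma}[Choice of the cut-off]\label{L:cutoff}
Let $d\geq5$, $q>\frac{d-1}2$ and $\vartheta:=\frac{d-1}{2q}\in(0,1)$. Let $\frac12\leq\rho<\sigma\leq1$ and $b\in L^q(B_\sigma)$. There is a Lipschitz function $0\leq\eta\leq1$ with $\eta=1$ in $B_\rho$, $\eta=0$ outside $B_\sigma$ and $|\nabla\eta|\leq\frac2{\sigma-\rho}$ such that for all $v\in W^{1,2}(B_\sigma)$
$$
\int|b|\,v^2|\nabla\eta|\leq\frac{c(d,q)}{(\sigma-\rho)^2}\|b\|_{L^q(B_\sigma)}\|v\|_{W^{1,2}(B_\sigma)}^{2\vartheta}\|v\|_{L^2(B_\sigma)}^{2-2\vartheta}.
$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T:1}]
In Steps~1 and~2 we improve the integrability of $\theta_+$. In Steps~3 and~4, which follow the ideas of \cite{FR94a}, we deduce that $u$ is bounded. Constants $C$ may depend on the solution.

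The claim is local, so we may assume that $\Omega$ is a ball and $f\in L^\infty(\Omega)$. Moving the gradient part of $f\mathbf 1_\Omega$ into the pressure, we may assume instead that $\nabla\cdot f=0$ and $f\in L^s(\Omega)$ for all $s<\infty$.

\step1 Renormalized inequality for the head pressure.

We have $u\otimes u\in L^2_\loc$ and $(u\cdot\nabla)u\in L^{4/3}_\loc$. Interior estimates for the Stokes system \cite[Chapter~IV]{Galdi} give $u\in W^{2,4/3}_\loc$ and $p,\theta\in L^2_\loc\cap W^{1,4/3}_\loc$. We may therefore multiply \eqref{eq} by $u\in L^4_\loc$, which gives \eqref{lei} with equality. Together with $-\Delta p=\sum_{i,j}\partial_iu_j\partial_ju_i$, this yields
$$
-\Delta\theta+u\cdot\nabla\theta=\sum_{i,j}\partial_iu_j\partial_ju_i-|\nabla u|^2+f\cdot u\leq g:=|f||u|.
$$
In particular, $\Delta\theta\in L^1_\loc$. Note that $g\in L^\beta_\loc$ for all $\beta<q$.

Let $F\in C^1(\R)$ be convex and piecewise $C^2$, with $F=0$ on $(-\infty,0]$ and $F'(t)\leq C(1+t_+^{1/2})$. We claim that for all Lipschitz $\varphi\geq0$ with compact support
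\begin{equation}\label{renorm}
\int F''(\theta)|\nabla\theta|^2\varphi\leq\int-F'(\theta)\nabla\theta\cdot\nabla\varphi+F(\theta)\,u\cdot\nabla\varphi+F'(\theta)g\varphi.
\end{equation}
Suppose first that $F''\in C_c(\R)$. Mollifying $\theta$ and using Fatou's lemma, we bound the left-hand side by $-\int F'(\theta)(\nabla\theta\cdot\nabla\varphi+\varphi\Delta\theta)$. We insert $-\Delta\theta\leq g-u\cdot\nabla\theta$ and use $\int u\cdot\nabla(F(\theta)\varphi)=0$ to obtain \eqref{renorm}. In general we approximate $F''$ monotonically from below, away from its jumps. The right-hand side converges because $|\theta|^{1/2}|\nabla\theta|$, $|\theta|^{3/2}|u|$ and $|\theta|^{1/2}g$ are locally integrable.

\step2 Higher integrability. We claim that for $2\leq\beta<q$
\begin{equation}\label{improve}
\theta_+\in L^\beta_\loc\quad\Longrightarrow\quad\theta_+\in L^{\frac{d}{d-2}\beta}_\loc.
\end{equation}

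By translation and scaling it suffices to consider $B_1\Subset\Omega$. For $L\geq1$, let $T\in C^1(\R)$ be equal to $t_+^{2\beta/3}$ for $t\leq L$ and affine for $t\geq L$. Then $F:=T^{3/2}$ is admissible in \eqref{renorm}, and
$$
FF''\geq\tfrac13(F')^2,\qquad F(t)\leq t_+^\beta,\qquad F'(t)\leq\beta t_+^{\beta-1}.
$$
The function $v:=F(\theta)^{1/2}$ satisfies $\frac43|\nabla v|^2\leq F''(\theta)|\nabla\theta|^2$, and so $v\in W^{1,2}_\loc$ by \eqref{renorm}. For $\varphi=\eta^2$ with $0\leq\eta\leq1$ supported in $\overline B_1$, Young's inequality gives the Caccioppoli inequality
$$
\int\eta^2|\nabla v|^2\leq12\int v^2|\nabla\eta|^2+2\int|u|v^2|\nabla\eta|+\beta\int_{B_1}\theta_+^{\beta-1}g.
$$
We take $\eta$ from Lemma~\ref{L:cutoff} with $b=|u|$ and apply Young's inequality once more. For $\frac12\leq\rho<\sigma\leq1$, we obtain
$$
\|v\|_{W^{1,2}(B_\rho)}^2\leq\frac12\|v\|^2_{W^{1,2}(B_\sigma)}+C(\sigma-\rho)^{-\frac2{1-\vartheta}}\int_{B_1}(\theta_+^\beta+g^\beta),
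$$
with $C$ independent of $L$. By the iteration lemma \cite[Lemma~6.1]{Giusti}, $v$ is bounded in $W^{1,2}(B_{1/2})$ uniformly in $L$. Sobolev's inequality and $L\to\infty$ prove \eqref{improve}.

Starting from $\beta=2$, we reach $\theta_+\in L^{(d-1)/2}_\loc$ after finitely many applications of \eqref{improve}. One further application gives $\theta_+\in L^{\beta_*}_\loc$ with $\beta_*=\frac{d(d-1)}{2(d-2)}>\frac d2$.

\step3 Morrey estimate. Assume $B_3\Subset\Omega$. We claim that there is $\nu\in(0,1)$ such that
\begin{equation}\label{morrey}
\int_{B_R(x_0)}|u|^2+|\nabla u|^2\leq CR^{d-4+\nu}\qquad\mbox{for all $x_0\in B_1$ and $R\leq\tfrac12$}.
\end{equation}

Fix $x_0\in\overline B_2$ and $0<\e\leq R\leq\frac12$. Let $\eta$ be a standard smooth cut-off function for $B_R(x_0)$ in $B_{2R}(x_0)$, and set
$$
\varrho:=(|x-x_0|^2+\e^2)^{\frac12},\qquad\Gamma:=\varrho^{4-d},\qquad S(R):=R^{2-d}\int_{B_{2R}(x_0)\setminus B_R(x_0)}|\theta|+|u|^2.
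$$
Direct computation shows that $-\Delta\Gamma$ is comparable to $\varrho^{2-d}$, and that
$$
u\cdot\nabla^2\Gamma u-\tfrac12|u|^2\Delta\Gamma=(d-2)(d-4)\varrho^{-d}\big((u\cdot(x-x_0))^2+\tfrac12\e^2|u|^2\big)\geq0.
$$
Testing \eqref{eq} with $\nabla\varphi$ gives $\int p\Delta\varphi+u\cdot\nabla^2\varphi\,u=0$. With $\varphi=\eta^2\Gamma$, we deduce $\int\eta^2\theta\Delta\Gamma\leq CS(R)$. Step~2 and H\"older's inequality then yield, as $\e\to0$,
\begin{equation}\label{kato}
\int_{B_R(x_0)}\frac{|\theta|}{|x-x_0|^{d-2}}\leq C(S(R)+R^\alpha),\qquad\alpha:=2-\frac d{\beta_*}>0.
\end{equation}
Hence the Newtonian potential $P$ of $|\theta|\mathbf 1_{B_2}$ is bounded on $\overline B_2$, and therefore on $\R^d$. The inequality $\int\frac{-\Delta P}P\zeta^2\leq\int|\nabla\zeta|^2$, applied to mollifications of $P$, implies
\begin{equation}\label{formbound}
\int|\theta|\zeta^2\leq C\int|\nabla\zeta|^2\qquad\mbox{for all $\zeta\in W_0^{1,2}(B_2)$}.
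\end{equation}

Now let $x_0\in B_1$ and $D:=\int\eta^2(|\nabla u|^2\varrho^{4-d}+|u|^2\varrho^{2-d})$. We use \eqref{lei} with $\varphi=\eta^2\Gamma$. Since $|\nabla\varphi|\leq C\eta\varrho^{3-d}$, we find
$$
D\leq CS(R)+C\Big(\int_{B_{2R}(x_0)}|\theta|\varrho^{2-d}\Big)^{\frac12}\Big(\int|\theta|\eta^2|u|^2\varrho^{4-d}\Big)^{\frac12}+CD^{\frac12}\Big(\int_{B_{2R}(x_0)}|f|^2\varrho^{6-d}\Big)^{\frac12}.
$$
The first integral is at most $C(S(R)+R^\alpha)$ by \eqref{kato}. The second is at most $C(D+S(R))$ by \eqref{formbound}, and the third is at most $CR^\alpha$. Thus $D\leq C(S(R)+R^\alpha)$. Letting $\e\to0$ and adding \eqref{kato}, we arrive at
$$
A(R):=\int_{B_R(x_0)}\frac{|\theta|+|u|^2}{|x-x_0|^{d-2}}+\frac{|\nabla u|^2}{|x-x_0|^{d-4}}\leq C(S(R)+R^\alpha).
$$
In particular $A(\frac12)\leq C$. For $R\leq\frac14$ we have $S(R)\leq C(A(2R)-A(R))$, and hence $A(R)\leq\frac C{C+1}A(2R)+R^\alpha$. Iteration gives $A(R)\leq CR^\nu$ for some $\nu\in(0,1)$, which implies \eqref{morrey}.

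\step4 Conclusion.

Set $\lambda:=4-\nu$. Let $M^s$ be the space of functions $w$ with $\int_{B_R(x)}|w|^s\leq CR^{d-\lambda}$ for all balls, and let $I_1w:=|\cdot|^{1-d}*w$. By Adams' theorem \cite{Ada75}, $I_1$ maps $M^s$ into $M^{s^*}$ for $1<s<\lambda$, where $\frac1{s^*}=\frac1s-\frac1\lambda$. For $s>\lambda$ and compactly supported $w\in M^s$, a dyadic decomposition shows that $I_1w$ is bounded.

By \eqref{morrey}, $u$ belongs locally in $B_1$ to $M^{s_0}$, where $\frac1{s_0}=\frac12-\frac1\lambda<\frac1\lambda$. Let $\chi\geq0$ be a cut-off function and $\mathcal E$ the fundamental solution of the Stokes system. Then $u-\mathcal E*(\chi f-\nabla\cdot(\chi u\otimes u))$ is smooth in the interior of $\{\chi=1\}$, and so locally in this set
$$
|u|\leq CI_1(\chi|u|^2)+C.
$$
If $u\in M^{s_j}$ locally and $\lambda<s_j<2\lambda$, it follows that $u\in M^{s_{j+1}}$ locally, where $\frac1\lambda-\frac1{s_{j+1}}=2(\frac1\lambda-\frac1{s_j})$. If $s_j=2\lambda$, we decrease it slightly first. After finitely many steps $s_j>2\lambda$, and then $u$ is locally bounded. The remaining assertions follow from linear theory for the Stokes system.
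\end{proof}

\section{Counterexample, proof of Theorem~\ref{T:negative}}

Let $d=k+m$ and write $x=(y,z)\in\R^k\times\R^m$. For $\kappa\in[0,1]$ and functions of $z$, we set
$$
Q_\kappa(\phi,\psi):=\nabla\phi\cdot\nabla\Delta\psi-\kappa\Delta\phi\Delta\psi,\qquad N_\kappa(\phi):=\Delta^2\phi-Q_\kappa(\phi,\phi).
$$
Given a finite nonempty set $Z\subset\R^m$, we write
$$
r:=\dist(\cdot,Z),\qquad[\phi]:=\sum_{i=1}^3\sup_{\R^m\setminus Z}r^i|\nabla^i\phi|.
$$

\begin{lemma}[Reduction to a scalar equation]\label{L:reduction}
Let $k\geq1$, $m\geq7$ and $\kappa=\frac1k$. Suppose that $\phi\in C^\infty(\R^m\setminus Z)$ satisfies $N_\kappa(\phi)=0$ and $[\phi]<\infty$. Then
$$
u_\phi(y,z):=\big(-\kappa\Delta\phi(z)\,y,\;\nabla\phi(z)\big),\qquad p_\phi(y,z):=\Delta\phi(z)-\tfrac12|\nabla\phi(z)|^2
$$
define a weak solution of \eqref{eq} in $\R^d$ with $f=0$. Moreover, $u_\phi,p_\phi\in L^3_\loc$, and \eqref{lei} holds with equality.
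\end{lemma}

\begin{proof}
Write $u=u_\phi$ and $p=p_\phi$. Outside $\R^k\times Z$ we have $\nabla\cdot u=(1-\kappa k)\Delta\phi=0$. The $z$-component of $-\Delta u+(u\cdot\nabla)u+\nabla p$ is $\nabla(-\Delta\phi+\frac12|\nabla\phi|^2+p)=0$, and its $y$-component is
$$
\kappa y\,\Delta^2\phi+\kappa^2(\Delta\phi)^2y-\kappa y\,\nabla\phi\cdot\nabla\Delta\phi=\kappa y\,N_\kappa(\phi)=0.
$$
So $(u,p)$ is a classical solution there, and $\nabla\cdot(\frac12\nabla|u|^2-\theta u)=|\nabla u|^2$.

On bounded sets, $|u|+|p|\leq Cr^{-2}$ and $|\nabla u|\leq Cr^{-3}$, while the $z$-component of $u$ is bounded by $Cr^{-1}$. Since $m\geq7$, the function $r^{-6}$ is locally integrable. It remains to extend four identities across $\R^k\times Z$: the one defining the weak gradient of $u$, the two equations in \eqref{eq}, and the energy identity. Each has the form $\nabla\cdot F=g$, where locally $|F|+|g|\leq Cr^{-6}$ and the $z$-component of $F$ is bounded by $Cr^{-5}$. We multiply the test function by a cut-off function of $z$ which vanishes on $\{r<\delta\}$, equals one on $\{r>2\delta\}$, and has gradient at most $C/\delta$. The resulting error is $O(\delta^{m-6})$ and vanishes as $\delta\to0$.
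\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:negative}]
For $\phi=h\log|z|$ we have $\Delta\phi=(m-2)h|z|^{-2}$, and thus
$$
N_\kappa(\phi)=\frac{(m-2)h}{|z|^4}\Big(-2(m-4)+2h+\kappa(m-2)h\Big).
$$
This vanishes for $h=\frac{2(m-4)}{2+\kappa(m-2)}$. For $k=1$ and $m=d-1$, Lemma~\ref{L:reduction} produces exactly \eqref{example}. Finally, $|x'|^{-2}\in L^q_\loc$ for $q<\frac{d-1}2$.
\end{proof}

\begin{remark}
The choice $m=7$, $k=d-7$ gives, for every $d\geq8$, an explicit suitable weak solution whose singular set has dimension $d-7$.
\end{remark}

\section{Everywhere singular solutions, proof of Theorem~\ref{T:everywhere}}

Throughout this section $m=7$. We write $\phi_n\to\phi$ if $\nabla^i\phi_n\to\nabla^i\phi$ in $L^{6/i}_\loc(\R^7)$ for $i=1,2,3$. This implies $u_{\phi_n}\to u_\phi$ in $W^{1,2}_\loc\cap L^3_\loc$ and $p_{\phi_n}\to p_\phi$ in $L^3_\loc$. The main step is to show that a singularity can be added anywhere at arbitrarily small cost.

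\begin{proposition}\label{P:glue}
There is $\kappa_0>0$ such that for every $\kappa\in(0,\kappa_0]$ there exists a class $\mathcal C$ of pairs $(Z,\phi)$, with $Z\subset\R^7$ finite and nonempty, $\phi\in C^\infty(\R^7\setminus Z)$, $N_\kappa(\phi)=0$ and $[\phi]<\infty$, which has the following properties.
\begin{itemize}
\item[(i)] There are $(\{0\},\phi_n)\in\mathcal C$ with $\phi_n\to0$.
\item[(ii)] For $(Z,\phi)\in\mathcal C$ and $z_0\notin Z$, there are $(Z\cup\{z_0\},\phi_n)\in\mathcal C$ with $\phi_n\to\phi$ and $\lim_{z\to z_0}\Delta\phi_n(z)=\infty$ for every $n$.
\end{itemize}
\end{proposition}

We first explain how the theorem follows.

\begin{proof}[Proof of Theorem~\ref{T:everywhere}]
Let $k=d-7\geq1/\kappa_0$ and $\kappa=1/k$. Let $\mathcal S$ be the closure of $\{(u_\phi,p_\phi):(Z,\phi)\in\mathcal C\}$ in the Fr\'echet space $(W^{1,2}_\loc\cap L^3_\loc)(\R^d;\R^d)\times L^3_\loc(\R^d)$. Equation \eqref{eq} and the energy equality pass to limits in this space. By Lemma~\ref{L:reduction}, $\mathcal S$ therefore consists of suitable weak solutions with $f=0$ and equality in \eqref{lei}.

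For a ball $B\subset\R^d$ and $n\in\mathbb N$, the set $\{(u,p)\in\mathcal S:\|u\|_{L^\infty(B)}\leq n\}$ is closed. It has empty interior in $\mathcal S$. Indeed, given $(Z,\phi)\in\mathcal C$, we pick $(y_0,z_0)\in B$ with $y_0\neq0$ and $z_0\notin Z$. Then (ii) approximates $(u_\phi,p_\phi)$ by elements of $\mathcal S$ whose velocity is essentially unbounded in $B$. By Baire's theorem, the solutions which are unbounded in every ball with rational center and radius are dense in $\mathcal S$. Since $(0,0)\in\mathcal S$ by (i), the claim follows.
\end{proof}

The building block for Proposition~\ref{P:glue} behaves like a multiple of $\log|z|$ at the origin, but decays at infinity. We construct it first for $\kappa=0$. We write $a\simeq b$ if $a/b$ is bounded above and below by positive constants.

\begin{lemma}[Radial profile]\label{L:profile}
There is a radial solution $\Phi\in C^\infty(\R^7\setminus\{0\})$ of $N_0(\Phi)=0$, vanishing at infinity, with the following property. With $\varrho=|z|$, the functions
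$$
V:=\varrho\,\partial_\varrho\Phi,\qquad H:=\varrho^2\Delta\Phi,\qquad J:=-\varrho^3\partial_\varrho\Delta\Phi
$$
satisfy $V\simeq H\simeq J\simeq\min\{1,\varrho^{-3}\}$ and $\sup V<5$. Moreover, $(V,H,J)=(3,15,30)+O(\varrho^{\sigma})$ as $\varrho\to0$ for some $\sigma>0$.
\end{lemma}

\begin{proof}
In the variable $s=\log\varrho$, the equation $N_0(\Phi)=0$ becomes
\begin{equation}\label{ode}
V'=H-5V,\qquad H'=2H-J,\qquad J'=(V-3)J.
\end{equation}
In particular,
\begin{equation}\label{ode2}
V''=-3V'+10V-J,\qquad V'''=-3V''+10V'-(V-3)J.
\end{equation}

\step1 Shooting from infinity.

The linearization of \eqref{ode} at the origin has eigenvalues $-5,-3,2$. The local stable manifold is a graph over the $(V,J)$-plane and contains a piece of the $V$-axis. In this manifold we choose a path from $(\delta,0,0)$ to $(-\delta,0,0)$, with $\delta>0$ small, along which $J>0$ except at the endpoints. Consider the maximal solutions with these initial values. They tend to zero exponentially as $s\to\infty$ and satisfy
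\begin{equation}\label{Hformula}
J\geq0,\qquad H(s)=\int_0^\infty e^{-2t}J(s+t)\,dt\geq0,\qquad(e^{5s}V)'=e^{5s}H\geq0.
\end{equation}
We say that a solution is of type I if $V<0$ at some time, and of type II if $V>3$, $V'<0$ and $V''>0$ at some time. Both conditions are open with respect to the initial value. Both persist as $s$ decreases: the first by \eqref{Hformula}, the second because it implies $V'''<0$ by \eqref{ode2}. So they exclude each other. The endpoints of the path give the solutions $(\pm\delta e^{-5s},0,0)$, one of each type. By connectedness, some solution with $J>0$ is of neither type, and we fix it.

For this solution $V\geq0$, so $e^{3s}J$ is nondecreasing. Hence $J$ cannot blow up backwards in finite time, and the solution exists on $\R$. By \eqref{Hformula}, $H$ and $V$ are positive.

\step2 We claim that $V<5$.

The function
$$
E:=(V-3)V'+\tfrac32(V-3)^2+J-30\log J\qquad\mbox{satisfies}\qquad E'=(V')^2+10(V-3)^2\geq0.
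$$
Suppose that $V(s_*)\geq5$. If $V$ is nonincreasing on $(-\infty,s_*]$, then $J\to0$ as $s\to-\infty$. By \eqref{ode2} we then have $V''>0$, and hence $V'<0$, for very negative $s$. The solution would be of type II, which is excluded.

Therefore $V$ has a local maximum $s_1$ with $V(s_1)\geq5$, and \eqref{ode2} gives $J(s_1)\geq50$. Let $s_0>s_1$ be the next time at which $V=3$. Since $J$ increases on $[s_1,s_0]$, the inequality $E(s_0)\geq E(s_1)$ yields
$$
J(s_0)\geq J(s_1)+\tfrac32(V(s_1)-3)^2\geq56.
$$
By \eqref{Hformula} we have $V(s_0+t)\geq3e^{-5t}$ for $t\geq0$. Integrating the equation for $J$, we find
$$
H(s_0)\geq J(s_0)\int_0^\infty e^{-5t}\exp\big(\tfrac35(1-e^{-5t})\big)\,dt\geq\tfrac{56}3(e^{3/5}-1)>15.
$$
This contradicts $H(s_0)=V'(s_0)+15\leq15$.

\step3 Asymptotics.

From $0<V<5$ we get $|J'|\leq3J$. Then \eqref{Hformula} gives $H\geq\frac15J$ and $V(s+1)\geq cJ(s)$ with $c>0$. So $J$ is bounded, and so is $H$. Since $E(s)\leq E(0)$ for $s\leq0$, $J$ stays away from zero as $s\to-\infty$. The $\alpha$-limit set is thus a compact invariant subset of $\{J>0\}$ on which $E'=0$. It consists of the single point $(3,15,30)$.

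The characteristic polynomial at this point is $\xi^3+3\xi^2-10\xi+30$, which has no roots on the imaginary axis. Hence the convergence is exponential. As $s\to\infty$, $V$ is integrable, so $e^{3s}J$ has a positive limit, and \eqref{Hformula} gives $V\simeq H\simeq e^{-3s}$. In view of the two limits, Step~2 implies $\sup V<5$. We set $\Phi(z):=-\int_{\log|z|}^\infty V\,ds$.
\end{proof}

Next we set up the perturbation argument. We fix $Z$ and let $r$ and $[\cdot]$ be as before. For $\phi\in C^\infty(\R^7\setminus Z)$ we have
$$
N_\kappa(\phi+\psi)=N_\kappa(\phi)+L\psi-Q_\kappa(\psi,\psi),\qquad L\psi:=\Delta^2\psi-Q_\kappa(\phi,\psi)-Q_\kappa(\psi,\phi).
$$
Given a positive weight $\omega\in C^\infty(\R^7\setminus Z)$, we define for $\psi,\zeta\in C_c^\infty(\R^7\setminus Z)$
$$
\mathcal A(\psi,\zeta):=\int\omega\,\zeta\,L\psi,\qquad\|\psi\|^2:=\sum_{i=0}^2\int\omega\,r^{2i-4}|\nabla^i\psi|^2.
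$$
We call $(\kappa,\phi,\omega)$ \emph{$M$-coercive} if $[\phi]+[\log\omega]\leq M$ and $\mathcal A(\psi,\psi)\geq M^{-1}\|\psi\|^2$ for all such $\psi$. We call it \emph{coercive} if this holds for some $M$.

Integration by parts gives
\begin{equation}\label{form}
\mathcal A(\psi,\zeta)=\sum_{|\alpha|,|\beta|\leq2}\int\omega\,a_{\alpha\beta}\,\partial^\alpha\psi\,\partial^\beta\zeta.
\end{equation}
Here $a_{\alpha\beta}$ is a universal polynomial in $\kappa$ and in the derivatives of orders one to three of $\phi$ and $\log\omega$, and each of its monomials contains $4-|\alpha|-|\beta|$ derivatives in total. If $[\phi]+[\log\omega]\leq M$, then \eqref{form} has the following consequences, with $C=C(M)$ and $\delta\leq1$.
\begin{itemize}
\item[(A)] $|\mathcal A(\psi,\zeta)|\leq C\|\psi\|\|\zeta\|$.
\item[(B)] Let $\tilde{\mathcal A}$ be the form of $(\tilde\kappa,\tilde\phi,\tilde\omega)$. Suppose that on the support of $\psi$
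$$
|\kappa-\tilde\kappa|+\Big|\log\frac{\omega}{\tilde\omega}\Big|+\sum_{i=1}^3r^i\Big(|\nabla^i(\phi-\tilde\phi)|+\Big|\nabla^i\log\frac\omega{\tilde\omega}\Big|\Big)\leq\delta.
$$
Then $|\mathcal A(\psi,\psi)-\tilde{\mathcal A}(\psi,\psi)|\leq C\delta\|\psi\|^2$.
\item[(C)] If $\chi_1^2+\chi_2^2=1$ and $[\chi_j]\leq\delta$, then $|\mathcal A(\psi,\psi)-\sum_j\mathcal A(\chi_j\psi,\chi_j\psi)|\leq C\delta\|\psi\|^2$. The same holds with $\|\cdot\|^2$ in place of $\mathcal A$.
\end{itemize}
Errors and corrections will be measured by
\begin{align*}
\|g\|_Y&:=\|\omega^{\frac12}r^2g\|_{L^2}+\|\omega^{\frac12}r^{\frac{11}2}g\|_{L^\infty},\\
\|\psi\|_X&:=\sum_{i=0}^3\Big(\|\omega^{\frac12}r^{i-2}\nabla^i\psi\|_{L^2}+\|\omega^{\frac12}r^{i+\frac32}\nabla^i\psi\|_{L^\infty}\Big).
\end{align*}

\begin{lemma}[Correction of approximate solutions]\label{L:correct}
For every $M\geq1$ there are $\delta,C>0$, depending only on $M$, such that the following holds. Suppose that $(\kappa,\phi,\omega)$ is $M$-coercive, and that for some $\ell>0$
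$$
\omega r^3\geq\ell^2\qquad\mbox{and}\qquad\|N_\kappa(\phi)\|_Y\leq\delta\ell.
$$
Then there is $\psi\in C^\infty(\R^7\setminus Z)$ such that $N_\kappa(\phi+\psi)=0$, the triple $(\kappa,\phi+\psi,\omega)$ is coercive, and
$$
\|\psi\|_X+\ell\,[\psi]\leq C\|N_\kappa(\phi)\|_Y.
$$
\end{lemma}

\begin{proof}
Let $\|g\|_Y<\infty$. We apply the Lax--Milgram lemma in the completion of $C_c^\infty(\R^7\setminus Z)$ under $\|\cdot\|$. It provides a distributional solution $\psi=:L^{-1}g$ of $L\psi=g$ in $\R^7\setminus Z$ with $\|\psi\|\leq C\|g\|_Y$.

On a ball $B=B_{r_0/2}(z)$ with $r_0=r(z)$, both $r$ and $\omega$ are comparable to their values at $z$. After rescaling to unit size, $L$ is the bi-Laplacian plus lower-order terms whose coefficients are smooth and bounded by $C(M)$. The interior $W^{4,s}$-estimates \cite{ADN}, with $s=2$ and with $s>7$, give on $B'=B_{r_0/4}(z)$
\begin{align*}
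\sum_{i=0}^3r_0^i\|\nabla^i\psi\|_{L^2(B')}&\leq C\big(\|\psi\|_{L^2(B)}+r_0^4\|g\|_{L^2(B)}\big),\\
\sum_{i=0}^3r_0^i\|\nabla^i\psi\|_{L^\infty(B')}&\leq C\big(r_0^{-\frac72}\|\psi\|_{L^2(B)}+r_0^4\|g\|_{L^\infty(B)}\big).
\end{align*}
A Whitney covering yields $\|L^{-1}g\|_X\leq C\|g\|_Y$. Directly from the definitions,
$$
[\psi]\leq\ell^{-1}\|\psi\|_X,\qquad\|Q_\kappa(\psi_1,\psi_2)\|_Y\leq C[\psi_1]\|\psi_2\|_X\leq C\ell^{-1}\|\psi_1\|_X\|\psi_2\|_X.
$$
For small $\delta$, the map $\psi\mapsto L^{-1}(Q_\kappa(\psi,\psi)-N_\kappa(\phi))$ is therefore a contraction on the set of $C^3$-functions with $\|\psi\|_X\leq C\|N_\kappa(\phi)\|_Y$. Its fixed point is smooth by elliptic regularity. Since $[\psi]\leq C\delta$, coercivity is preserved by (B) after decreasing $\delta$.
\end{proof}

\begin{lemma}[Building block]\label{L:block}
Let $Z=\{0\}$. There are $\gamma\in(3,4]$, $\kappa_0>0$ and a weight $W\simeq1+|z|^{-\gamma}$, with $|\nabla^i\log W|\leq C|z|^{-i-3}$ for $|z|\geq1$ and $0\leq i\leq3$, such that the following holds. For every $\kappa\in(0,\kappa_0]$ there is a solution $\Phi_\kappa\in C^\infty(\R^7\setminus\{0\})$ of $N_\kappa(\Phi_\kappa)=0$ for which $(\kappa,\Phi_\kappa,W)$ is coercive and
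\begin{equation}\label{block}
|\nabla^i\Phi_\kappa|\leq C|z|^{-i}\min\{1,|z|^{-2}\}\quad(i=1,2,3),\qquad\liminf_{z\to0}|z|^2\Delta\Phi_\kappa\geq1.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi,V,H,J,\sigma$ be as in Lemma~\ref{L:profile}. Note that $\Phi\leq0$ and $|z|^i|\nabla^i\Phi|\leq CV$ for $i=1,2,3$. We set
$$
W:=e^{-(1+\tau)\Phi},\qquad\gamma:=3(1+\tau),\qquad\mbox{where }0<\tau\leq\tau_0\leq\min\{\tfrac13,\tfrac\sigma2\}\mbox{ and }(1+\tau_0)\sup V<5.
$$
This weight has the stated size and decay.

\step1 We claim that $(0,\Phi,W)$ is coercive if $\tau$ is small.

Until $\tau$ is fixed, constants do not depend on it. For $\kappa=0$ we have
$$
WL\psi=\nabla\cdot(W\nabla\Delta\psi)+\tau W\nabla\Phi\cdot\nabla\Delta\psi-W\nabla\Delta\Phi\cdot\nabla\psi.
$$
Accordingly, we write $\mathcal A(\psi,\psi)=K_1+K_2+K_3$. With $U:=W^{1/2}\nabla\psi$, two integrations by parts give
$$
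K_1=\int\nabla(W^{\frac12}U):\nabla(W^{-\frac12}U)=\int|\nabla U|^2-\frac{(1+\tau)^2V^2}{4|z|^2}|U|^2.
$$
Hardy's inequality in $\R^7$ reads $\int|\nabla U|^2\geq\frac{25}4\int|z|^{-2}|U|^2$. By the choice of $\tau_0$, it follows that
$$
K_1\geq c\int|\nabla U|^2\geq c'\int W\big(|\nabla^2\psi|^2+|z|^{-2}|\nabla\psi|^2\big).
$$
The equation $N_0(\Phi)=0$ gives $\nabla\cdot(W\nabla\Delta\Phi)=\tau WVJ|z|^{-4}$, and hence
$$
K_3=\frac\tau2\int WVJ\frac{\psi^2}{|z|^4}\geq c\tau\int WV^2\frac{\psi^2}{|z|^4}.
$$
Finally, $|\nabla\cdot(W\nabla\Phi)|\leq CWV|z|^{-2}$, so that
$$
|K_2|=\tau\Big|\int\Delta\psi\,\big(W\nabla\Phi\cdot\nabla\psi+\psi\nabla\cdot(W\nabla\Phi)\big)\Big|\leq C\tau K_1+C\sqrt{\tau K_1K_3}.
$$
We fix $\tau$ so small that $\mathcal A(\psi,\psi)\geq\frac12(K_1+K_3)$. The term $K_3$ controls $\int_{B_1}W|z|^{-4}\psi^2$. Outside $B_1$ the weight is bounded, and we use the Hardy inequality $\int|z|^{-4}\psi^2\leq\frac49\int|z|^{-2}|\nabla\psi|^2\leq CK_1$. This proves the claim.

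\step2 Passing to $\kappa>0$.

Let $c_\kappa:=\frac2{2+5\kappa}$. By Step~1 and (B), the triple $(\kappa,c_\kappa\Phi,W)$ is $M$-coercive for small $\kappa$, with $M$ independent of $\kappa$. Since $1-c_\kappa=\frac52\kappa c_\kappa$, we have
$$
N_\kappa(c_\kappa\Phi)=\kappa c_\kappa^2|z|^{-4}\big(H^2-\tfrac52VJ\big).
$$
The bracket vanishes at $(3,15,30)$, so it is bounded in modulus by $C\min\{|z|^\sigma,|z|^{-6}\}$. As $\frac32\tau<\sigma$, this gives $\|N_\kappa(c_\kappa\Phi)\|_Y\leq C\kappa$. Moreover, $W|z|^3\geq c>0$. For small $\kappa$, Lemma~\ref{L:correct} provides a solution $\Phi_\kappa=c_\kappa\Phi+\psi$ such that $(\kappa,\Phi_\kappa,W)$ is coercive and $\|\psi\|_X+[\psi]\leq C\kappa$. In particular, $\liminf_{z\to0}|z|^2\Delta\Phi_\kappa\geq15c_\kappa-C\kappa\geq1$.

It remains to improve the decay. For $|z|\geq1$ and $0\leq i\leq3$ we know that $|\nabla^i\Phi_\kappa|\leq C|z|^{-i-3/2}$. Let $\chi$ be smooth, vanish in $B_1$ and equal one outside $B_2$. The equation gives $|\Delta^2(\chi\Phi_\kappa)|\leq C(1+|z|)^{-7}$. By Liouville's theorem, $\chi\Phi_\kappa$ is the convolution of this function with the fundamental solution of $\Delta^2$, which is a multiple of $|z|^{-3}$. Hence $|\nabla^i\Phi_\kappa|\leq C|z|^{-i-3}\log|z|$ for $|z|\geq2$ and $i\leq3$, and \eqref{block} follows.
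\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:glue}]
Let $\gamma,\kappa_0,W$ and $\Phi_\kappa$ be as in Lemma~\ref{L:block}. We define $\mathcal C$ as the class of all pairs $(Z,\phi)$ with $N_\kappa(\phi)=0$ in $\R^7\setminus Z$ such that $(\kappa,\phi,\omega)$ is coercive for some weight $\omega\simeq1+r^{-\gamma}$.

By scaling, $(\kappa,\Phi_\kappa(\cdot/\e),W(\cdot/\e))$ is $M$-coercive with $M$ independent of $\e>0$. By \eqref{block} and dominated convergence, $\Phi_\kappa(\cdot/\e)\to0$ as $\e\to0$. This proves (i).

For (ii), let $(Z,\phi)\in\mathcal C$ with weight $\omega$, and let $z_0\notin Z$. We set
$$
t:=|z-z_0|,\qquad t_0:=\tfrac12\dist(z_0,Z),\qquad\tilde r:=\min\{r,t\}.
$$
Then $\tilde r=t$ and $r\simeq1$ on $\{t<t_0\}$, while $r\leq3t$ and $\tilde r\simeq r$ on $\{t\geq t_0\}$. For small $\e>0$ we define
$$
\Phi^\e:=\Phi_\kappa\Big(\frac{\cdot-z_0}\e\Big),\qquad W^\e:=W\Big(\frac{\cdot-z_0}\e\Big),\qquad\phi_\e:=\phi+\Phi^\e,\qquad\omega_\e:=\omega W^\e.
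$$
From now on, $[\cdot]$ and all norms refer to $Z\cup\{z_0\}$, that is, to $\tilde r$, and to the weight $\omega_\e$. Constants may depend on $Z,\phi,\omega,z_0,\kappa$, but not on $\e$.

\step1 We claim that $(\kappa,\phi_\e,\omega_\e)$ is $M$-coercive for small $\e$, with $M$ independent of $\e$.

Clearly $[\phi_\e]+[\log\omega_\e]\leq C$. Choose $\chi_1,\chi_2$ as fixed smooth functions of $\log t/\log\e$ such that $\chi_1^2+\chi_2^2=1$, $\chi_1$ is supported in $\{t\leq\e^{1/3}\}$ and $\chi_2$ is supported in $\{t\geq\e^{2/3}\}$. Then $[\chi_j]\leq C/|\log\e|$. By (C), it suffices to prove a uniform coercivity estimate for test functions supported in either of these two sets.

On $\{t\leq\e^{1/3}\}$, our triple is $C\e^{1/3}$-close in the sense of (B) to $(\kappa,\Phi^\e,\omega(z_0)W^\e)$. The latter is coercive uniformly in $\e$, by scaling.

On $\{t\geq\e^{2/3}\}$, our triple is $C\e^{2/3}$-close to $(\kappa,\phi,\omega)$, by Lemma~\ref{L:block}. The latter is coercive for the norm built from $r$ and $\omega$. This norm is equivalent to the one built from $\tilde r$ and $\omega$, because the inequalities of Hardy and Rellich in dimension seven give
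$$
\int_{\{t<t_0\}}t^{-4}\psi^2+t^{-2}|\nabla\psi|^2\leq C\|\psi\|_{W^{2,2}(\{t<t_0\})}^2.
$$
In both cases, (B) yields the claim.

\step2 We claim that
\begin{equation}\label{error}
\omega_\e\tilde r^3\geq c\e^3\qquad\mbox{and}\qquad\|N_\kappa(\phi_\e)\|_Y\leq C\e^2.
\end{equation}

The first bound follows from $\omega_\e\simeq(1+r^{-\gamma})(1+(\e/t)^\gamma)$ and $\gamma>3$. For the second, we use that $\phi$ and $\Phi^\e$ are solutions, so that $N_\kappa(\phi_\e)=-Q_\kappa(\phi,\Phi^\e)-Q_\kappa(\Phi^\e,\phi)$. By \eqref{block},
$$
|N_\kappa(\phi_\e)|\leq Ca_\e\,(r^{-1}t^{-3}+r^{-3}t^{-1}),\qquad a_\e:=\min\{1,(\e/t)^2\}.
$$
Since $\gamma\leq4$, we have $\omega_\e^{1/2}a_\e\leq C(1+r^{-2})(\e/t)^2$. Hence $\omega_\e^{1/2}\tilde r^{11/2}|N_\kappa(\phi_\e)|$ is bounded by $C\e^2t^{1/2}$ on $\{t<t_0\}$, and by $C\e^2(1+r^{-2})r^{5/2}t^{-3}$ on $\{t\geq t_0\}$. Altogether,
$$
\omega_\e^{\frac12}\tilde r^{\frac{11}2}|N_\kappa(\phi_\e)|\leq C\e^2\min\{\tilde r^{\frac12},\tilde r^{-\frac12}\}.
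$$
As $\tilde r^{-7}\min\{\tilde r,\tilde r^{-1}\}$ is integrable on $\R^7$, this proves \eqref{error}.

\step3 Conclusion.

For small $\e$, Steps~1 and~2 allow us to apply Lemma~\ref{L:correct} with $\ell=c\e^{3/2}$. We obtain $\psi_\e$ with $[\psi_\e]\leq C\e^{1/2}$ such that $\phi_\e+\psi_\e$ is a solution and $(\kappa,\phi_\e+\psi_\e,\omega_\e)$ is coercive. For fixed $\e$ we have $\omega_\e\simeq1+\tilde r^{-\gamma}$, and thus $(Z\cup\{z_0\},\phi_\e+\psi_\e)\in\mathcal C$. By \eqref{block},
$$
\liminf_{z\to z_0}t^2\Delta(\phi_\e+\psi_\e)\geq1-C\e^{\frac12}>0,\qquad|\nabla^i(\phi_\e+\psi_\e-\phi)|\leq C(a_\e+\e^{\frac12})\tilde r^{-i}\quad(i=1,2,3).
$$
Since $\tilde r^{-6}$ is locally integrable, dominated convergence gives $\phi_\e+\psi_\e\to\phi$ as $\e\to0$. This proves (ii).
\end{proof}

\appendix

\section{Proof of Lemma~\ref{L:cutoff}}

\begin{proof}[Proof of Lemma~\ref{L:cutoff}]
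Write $S_t=\partial B_t$, and let $I$ be the set of radii $t\in(\rho,\sigma)$ with
$$
\int_{S_t}|b|^q\leq\frac2{\sigma-\rho}\int_{B_\sigma}|b|^q.
$$
Chebyshev's inequality gives $|I|\geq\frac12(\sigma-\rho)$. We define $\eta(x):=|I\cap(|x|,\infty)|/|I|$. This function has the required values, $|\nabla\eta|\leq\frac2{\sigma-\rho}$, and its gradient vanishes almost everywhere outside the spheres $S_t$ with $t\in I$.

Let $q'=\frac q{q-1}$. Since $\frac1{2q'}=\frac12-\frac\vartheta{d-1}$, Sobolev's inequality on the $(d-1)$-dimensional sphere and interpolation give
$$
\|v\|_{L^{2q'}(S_t)}\leq c\|v\|_{W^{1,2}(S_t)}^\vartheta\|v\|_{L^2(S_t)}^{1-\vartheta},
$$
uniformly in $t\in[\frac12,1]$. By H\"older's inequality on each sphere,
$$
\int|b|v^2|\nabla\eta|\leq\frac2{\sigma-\rho}\int_I\|b\|_{L^q(S_t)}\|v\|_{L^{2q'}(S_t)}^2\,dt\leq\frac{c\|b\|_{L^q(B_\sigma)}}{(\sigma-\rho)^{1+\frac1q}}\int_\rho^\sigma\|v\|_{W^{1,2}(S_t)}^{2\vartheta}\|v\|_{L^2(S_t)}^{2-2\vartheta}\,dt.
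$$
H\"older's inequality in $t$ completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ada75} D.\ R.\ Adams, A note on Riesz potentials. \textit{Duke Math.\ J.} {\bf 42} (1975), 765--778.
\bibitem{ADN} S.\ Agmon, A.\ Douglis and L.\ Nirenberg, Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions. I. \textit{Comm.\ Pure Appl.\ Math.} {\bf 12} (1959), 623--727.
\bibitem{AD} D.\ Albritton and H.\ Dong, Regularity properties of passive scalars with rough divergence-free drifts. \textit{arXiv:2107.12511}.
\bibitem{AAKT} S.\ Armstrong, B.\ Avelin, T.\ Kuusi and A.\ Turpeinen, Coarse ellipticity and De Giorgi--Nash--Moser theory in the optimal range. \textit{arXiv:2610.11879}.
\bibitem{BGLWX} J.\ Bang, C.\ Gui, H.\ Liu, Y.\ Wang and C.\ Xie, Rigidity of steady solutions to the Navier--Stokes equations in high dimensions and its applications. Preprint, 2023.
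\bibitem{BS21} P.\ Bella and M.\ Sch\"affner, Local boundedness and Harnack inequality for solutions of linear nonuniformly elliptic equations. \textit{Comm.\ Pure Appl.\ Math.} {\bf 74} (2021), 453--477.
\bibitem{BS22} P.\ Bella and M.\ Sch\"affner, Local boundedness for $p$-Laplacian with degenerate coefficients. arXiv preprint, 2022.
\bibitem{CKN} L.\ Caffarelli, R.\ Kohn and L.\ Nirenberg, Partial regularity of suitable weak solutions of the Navier--Stokes equations. \textit{Comm.\ Pure Appl.\ Math.} {\bf 35} (1982), 771--831.
\bibitem{DS12} H.\ Dong and R.\ M.\ Strain, On partial regularity of steady-state solutions to the 6D Navier--Stokes equations. \textit{Indiana Univ.\ Math.\ J.} {\bf 61} (2012), 2211--2229.
\bibitem{DR06} P.\ G.\ Drazin and N.\ Riley, \textit{The Navier--Stokes equations: a classification of flows and exact solutions}, Cambridge University Press, 2006.
\bibitem{FSS98} B.\ Franchi, R.\ Serapioni and F.\ Serra Cassano, Irregular solutions of linear degenerate elliptic equations. \textit{Potential Anal.} {\bf 9} (1998), 201--216.
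\bibitem{FR94a} J.\ Frehse and M.\ R\r{u}\v{z}i\v{c}ka, On the regularity of the stationary Navier--Stokes equations. \textit{Ann.\ Scuola Norm.\ Sup.\ Pisa Cl.\ Sci.\ (4)} {\bf 21} (1994), 63--95.
\bibitem{FR94b} J.\ Frehse and M.\ R\r{u}\v{z}i\v{c}ka, Regularity for the stationary Navier--Stokes equations in bounded domains. \textit{Arch.\ Rational Mech.\ Anal.} {\bf 128} (1994), 361--380.
\bibitem{FR95} J.\ Frehse and M.\ R\r{u}\v{z}i\v{c}ka, Existence of regular solutions to the stationary Navier--Stokes equations. \textit{Math.\ Ann.} {\bf 302} (1995), 699--717.
\bibitem{FR96} J.\ Frehse and M.\ R\r{u}\v{z}i\v{c}ka, Existence of regular solutions to the steady Navier--Stokes equations in bounded six-dimensional domains. \textit{Ann.\ Scuola Norm.\ Sup.\ Pisa Cl.\ Sci.\ (4)} {\bf 23} (1996), 701--719.
\bibitem{FR98} J.\ Frehse and M.\ R\r{u}\v{z}i\v{c}ka, A new regularity criterion for steady Navier--Stokes equations. \textit{Differential Integral Equations} {\bf 11} (1998), 361--368.
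\bibitem{Galdi} G.\ P.\ Galdi, \textit{An introduction to the mathematical theory of the Navier--Stokes equations. Steady-state problems}, 2nd ed., Springer, 2011.
\bibitem{Ger79} C.\ Gerhardt, Stationary solutions to the Navier--Stokes equations in dimension four. \textit{Math.\ Z.} {\bf 165} (1979), 193--197.
\bibitem{Giusti} E.\ Giusti, \textit{Direct methods in the calculus of variations}, World Scientific, 2003.
\bibitem{Kon07} M.\ Kontovourkis, On elliptic equations with low-regularity divergence-free drift terms and the steady-state Navier--Stokes equations in higher dimensions. Thesis, University of Minnesota, 2007.
\bibitem{LY22} Y.\ Y.\ Li and Z.\ Yang, Regular solutions of the stationary Navier--Stokes equations on high dimensional Euclidean space. \textit{Comm.\ Math.\ Phys.} {\bf 394} (2022), 711--734.
\bibitem{Lu19} X.\ Luo, Stationary solutions and nonuniqueness of weak solutions for the Navier--Stokes equations in high dimensions. \textit{Arch.\ Ration.\ Mech.\ Anal.} {\bf 233} (2019), 701--747.
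\bibitem{MP96} R.\ Mazzeo and F.\ Pacard, A construction of singular solutions for a semilinear elliptic equation using asymptotic analysis. \textit{J.\ Differential Geom.} {\bf 44} (1996), 331--370.
\bibitem{Pac93} F.\ Pacard, Existence and convergence of positive weak solutions of $-\Delta u=u^{n/(n-2)}$ in bounded domains of $\R^n$, $n\geq3$. \textit{Calc.\ Var.\ Partial Differential Equations} {\bf 1} (1993), 243--265.
\bibitem{Riv95} T.\ Rivi\`ere, Everywhere discontinuous harmonic maps into spheres. \textit{Acta Math.} {\bf 175} (1995), 197--226.
\bibitem{Str88} M.\ Struwe, On partial regularity results for the Navier--Stokes equations. \textit{Comm.\ Pure Appl.\ Math.} {\bf 41} (1988), 437--458.
\bibitem{Str95} M.\ Struwe, Regular solutions of the stationary Navier--Stokes equations on $\R^5$. \textit{Math.\ Ann.} {\bf 302} (1995), 719--741.
\bibitem{Sve11} V.\ \v{S}ver\'ak, On Landau's solutions of the Navier--Stokes equations. \textit{J.\ Math.\ Sci.\ (N.Y.)} {\bf 179} (2011), 208--228.
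\end{thebibliography}

\end{document}
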